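\documentclass[11pt,letterpaper]{article}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}{Question}
\renewcommand{\thequest}{\Alph{quest}}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sm}{\mathcal{S}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vb}{\mathrm{vb}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\eps}{\varepsilon}

\title{Non-smoothable $C^0$ symplectic manifolds\\ and related questions}
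\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Darboux charts can be glued along local $C^0$ limits of symplectic embeddings. We ask whether the resulting $C^0$ symplectic manifolds differ from smooth ones, and show that they do. In every even dimension at least $70$, we construct a closed $C^0$ symplectic manifold which has no smooth structure at all. In every even dimension at least $34$, we construct closed symplectic manifolds which are symplectically homeomorphic but not diffeomorphic. As applications, a symplectic homeomorphism can change the diffeomorphism type of a smooth Lagrangian, and it need not be a global limit of diffeomorphisms. The non-smoothable examples arise by placing a singular gluing map between the two ends of a non-Weinstein Liouville manifold and capping off the result.
\end{abstract}

\section{Introduction}

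Our subject is the amount of smooth information that symplectic topology retains under $C^0$ limits. By the Eliashberg--Gromov theorem, a diffeomorphism which is a $C^0$ limit of symplectic maps is symplectic. This leads to the following notions; see~\cite{HLS,BO}.

\begin{defn}
A homeomorphism $h$ between symplectic manifolds is \emph{symplectic} if $h$ and $h^{-1}$ are, near every point, uniform limits of smooth symplectic embeddings. A \emph{$C^0$ symplectic manifold} is a topological manifold with an atlas in $(\R^{2n},\omega_0)$ whose transition maps are symplectic homeomorphisms.
\end{defn}

Many rigidity theorems say that a limit which happens to be smooth is equivalent to the smooth objects approximating it. Humili\`ere, Leclercq and Seyfaddini~\cite{HLS} proved that a smooth image of a Lagrangian under a symplectic homeomorphism is Lagrangian. Atallah, Chass\'e, Leclercq and Shelukhin~\cite{ACLS} went further for \emph{$H$-rational} Lagrangians, those for which $\omega(H_2(M,L;\Z))$ is discrete. They showed that a smooth image of such an $L$ under a $C^0$ limit of Hamiltonian diffeomorphisms has the same group of periods. When the nearby Lagrangian conjecture holds for $L$, it is even Hamiltonian isotopic to $L$. That conjecture has since been disproved in general~\cite{OAI}.

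Behind these results lie two foundational questions about the ambient manifolds.

\begin{quest}[Existence]\label{q:exist}
Is every closed $C^0$ symplectic manifold homeomorphic to a smooth symplectic manifold?
\end{quest}

\begin{quest}[Uniqueness]\label{q:unique}
If two closed symplectic manifolds are symplectically homeomorphic, are they symplectomorphic?
\end{quest}

The best-known case of Question~\ref{q:exist}, usually attributed to Hofer, asks whether a sphere of dimension at least four can be $C^0$ symplectic. Cristofaro-Gardiner and Zhang~\cite{CGZ} showed that $C^0$ symplectic manifolds carry bi-Lipschitz structures, which is a restriction in dimension four. To our knowledge, no example answering either question was known.

\subsection{Main results}

Both answers are negative. The first theorem is a symplectic counterpart of Kervaire's non-smoothable manifold~\cite{Ke}.

\begin{thm}\label{thm:main}
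In every even dimension $2n\geq 70$, there is a closed connected $C^0$ symplectic manifold which is not homeomorphic to any smooth manifold.
\end{thm}

The second is a counterpart of Milnor's exotic spheres.

\begin{thm}\label{thm:unique}
In every even dimension $2n\geq 34$, there are closed connected symplectic manifolds $M_0$ and $M_1$ which are symplectically homeomorphic but not diffeomorphic. One can take $M_0$ to be a nilmanifold.
\end{thm}

Here is the idea for Theorem~\ref{thm:main}. We build a symplectic homeomorphism which changes the smooth structure by a nonzero class in $[\,\cdot\,,\Top/O]$, and glue two smooth pieces along it. The result is non-smoothable if the class cannot be absorbed by changing the smooth structures of the pieces. Weinstein handles can prevent this, but they can only be attached to a \emph{convex} boundary. We therefore glue in the middle of a Liouville manifold with two convex ends, so that both sides are accessible to handles.

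\subsection{Related questions}

\subsubsection{$C^0$ rigidity of Lagrangians}
The rigidity results above leave open whether symplectic homeomorphisms remember the smooth structure of a Lagrangian. They do not, even in the rational setting of~\cite{ACLS}.

\begin{cor}\label{cor:lag}
There is a symplectic homeomorphism between closed symplectic manifolds which maps a smooth $H$-rational Lagrangian $L_0$ onto a smooth $H$-rational Lagrangian $L_1$ not diffeomorphic to $L_0$.
\end{cor}

\subsubsection{Local and global limits}
On a closed manifold, symplectic homeomorphisms are often defined instead as global $C^0$ limits of symplectomorphisms. The two definitions are not equivalent.

\begin{cor}\label{cor:global}
There is a symplectic homeomorphism of a closed connected symplectic manifold to itself which is not a uniform limit of diffeomorphisms.
\end{cor}

\subsubsection{Earlier work used in the proofs}
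The commutator of a Dehn twist with cotangent lifts of diffeomorphisms was introduced by Dimitroglou Rizell and Evans~\cite{DRE}. Casals, Keating and Smith~\cite{CKS} realized exotic diffeomorphisms of a disc as symplectomorphisms of a non-standard form. Our way of twisting by a framing is modelled on the Bredon pairing~\cite{Br}. Its input is Milnor's topologically trivial vector bundle on a Moore space~\cite{Mi}, propagated by composition as in~\cite{BL,CSS1}. Rescaling a symplectomorphism of a ball is the Alexander trick; compare~\cite{Mc2}. Symplectic mapping tori have been used by Seidel to study flux; see~\cite[\S1.1]{Bu}. Liouville domains with two ends are due to McDuff, Geiges and Mitsumatsu~\cite{Mc1,Ge,Mit}, and in all dimensions to Massot, Niederkr\"uger and Wendl~\cite{MNW}. The caps are those of Conway--Etnyre~\cite{CoE} and Lazarev~\cite{La}.

\section{Smoothing invariants}\label{sec:inv}

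Section~\ref{sec:diff} recalls the invariants that we use, and Section~\ref{sec:product} contains the one computation that we need. We write $V^+$ for the one-point compactification, $A_+$ for $A$ with a disjoint base point, and $P^j=S^{j-1}\cup_7e^j$ for the mod $7$ Moore space.

\subsection{Difference classes}\label{sec:diff}

Our reference is~\cite[Essays IV and V]{KS}. For a based space $A$ of finite homotopy type, set $\Sm(A)=[A,\Top/O]$, and similarly for pairs. Whitney sum makes $\Top/O$ an infinite loop space~\cite{BV} with finite homotopy groups. Thus $\Sm(A)$ is a finite abelian group, and stable maps act on these groups. An element is a stable vector bundle with a topological trivialization; forgetting the latter gives $\vb:\Sm(A)\to\widetilde{KO}(A)$.

We call a class \emph{$7$-essential} if its order is divisible by $7$. Every nonzero class in $\Sm(P^j)$ is $7$-essential. For $0<i<82$, the stable stem $\pi_i^s$ has $7$-torsion only if $i\equiv-1 \pmod{12}$~\cite[\S4.4]{Ra}. Together with~\cite{KM}, this gives
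\begin{equation}\label{eq:even}
\pi_i(\Top/O)\text{ has order prime to $7$ for all even $i<82$.}
\end{equation}

Let $E,E'$ be vector bundles over $A$. An isomorphism of their underlying microbundles which is fibrewise smooth over $A'\subseteq A$ has a difference class in $\Sm(A,A')$. This class is natural, homotopy invariant, and additive under compositions and direct sums. Its image under $\vb$ is the usual difference class of $E$ and $E'$, identified over $A'$ by the derivative. We use it in two ways.

First, the germs of a homeomorphism $h:V\to V'$ of smooth manifolds identify the microbundles of $TV$ and $h^*TV'$. This gives $\varsigma(h)\in\Sm(V_+)$, which lifts to a class relative to any open set where $h$ is a diffeomorphism. It is compatible with restriction to open sets and invariant under isotopy and concordance. Moreover,
\begin{equation}\label{eq:chain}
\varsigma(h'\circ h)=\varsigma(h)+h^*\varsigma(h'),\qquad
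\varsigma(h\times h')=\mathrm{pr}_1^*\varsigma(h)+\mathrm{pr}_2^*\varsigma(h').
\end{equation}

Second, let $g:A\to\Diff(V)$ be a based family supported in a closed set $U$. A \emph{trivialization} of $g$ is a based null-homotopy $g^v$, $v\in[0,1]$, through homeomorphisms supported in $U$. Over $A\times[0,1]\times V$, the germs of the maps $g^v_a$ define a class
\[
\sigma(g)\in\Sm\big(\Sigma A\wedge V/(V\setminus U)\big).
\]
For compact supports we regard it in $\Sm(\Sigma A\wedge V^+)$. A single diffeomorphism is the case $A=S^0$. This class has the following properties.
\begin{itemize}
\item[(S1)] It is invariant under homotopies of trivialized families, and natural in $A$ and under conjugation. Extending by the identity along an open embedding pulls it back by the collapse map.
\item[(S2)] Its restriction to a subset of $V$ depends only on the germs of the $g^v_a$ along that subset.
\item[(S3)] Suppose that $A=A'\wedge Z^+$ for a manifold $Z$, and that the family is smooth and compactly supported in $z\in Z$. Then the family $(x,z)\mapsto(g_{a',z}(x),z)$ on $V\times Z$, indexed by $A'$, has the same class.
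\item[(S4)] For compactly supported families on $\R^j$, it does not depend on the trivialization.
\end{itemize}
The first two follow from the definition, and (S4) holds because $\Homeo_c(\R^j)$ is contractible by the Alexander trick. For (S3), use an exponential map of $Z$ to form the germs
\begin{equation}\label{eq:germ}
(x',z')\longmapsto\big(g^v_{a',\,z+t(z'-z)}(x'),\,z'\big),\qquad t\in[0,1].
\end{equation}
They deform the total germ at $(x,z)$ to the sum of the vertical germ and the identity.

\subsection{A product at the prime $7$}\label{sec:product}

Recall that the $J$-homomorphism maps $\pi_{11}(O)$ onto $\pi_{11}^s=\Z/504$, and that $7\mid504$.

\begin{lem}\label{lem:product}
Let $\gamma$ generate $\pi_{11}^s$, and let $x\in\Sm(P^{20})$ satisfy $\vb(x)\neq0$. Then $\gamma\cdot x\neq0$ in $\Sm(P^{31})$.
\end{lem}

\begin{proof}
Set $A'=S^{17}\cup_\gamma e^{29}$ and $A=A'\wedge S^3=S^{20}\cup_\gamma e^{32}$. Suppose that $\gamma\cdot x=0$. Then $x$ extends from $P^{20}=S^{17}\wedge P^3$ to $A'\wedge P^3$. Consider the cofibre sequence
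\[
A'\wedge S^2\longrightarrow A'\wedge P^3\longrightarrow A\overset{7}{\longrightarrow}A .
\]
Since $\pi_{19}(BO)=\pi_{31}(BO)=0$, the vector bundle of the extension is pulled back from some $\xi\in\widetilde{KO}(A)$. As $\vb(x)\neq0$, the class $\xi|_{S^{20}}$ is not divisible by $7$. The pullback of $\xi$ is topologically trivial, so $\xi=7w$ for some $w\in[A,B\Top]$.

The groups $\pi_{19}^s$ and $\pi_{31}^s$ have no $7$-torsion. Hence a multiple of $w$ by an integer prime to $7$ is fibre homotopy trivial. By Sullivan's theorem~\cite[Chapters 4 and 5]{MM}, the Hirzebruch class of a fibre homotopy trivial topological bundle is the Chern character of an element of $K[\frac12]$. (The usual normalizations differ by the Adams operation $\psi^2$, which does not affect this statement.) Products vanish on the suspension $A$, so we get
\begin{equation}\label{eq:sullivan}
\tfrac17\big(L(\xi)-1\big)=L(w)-1\in\ch\big(\widetilde K(A)\otimes\Z_{(7)}\big).
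\end{equation}

Let $y,y'$ generate $H^{20}(A;\Z)$ and $H^{32}(A;\Z)$. The image of $\ch$ is spanned by $y+ey'$ and $y'$, where $e$ represents the $e$-invariant of $\gamma$. By~\cite{Ad}, $7e$ is a unit of $\Z_{(7)}$. Write $\ch(\xi\otimes\C)=a(y+ey')+by'$ with $a,b\in\Z$ and $7\nmid a$. Modulo products, $L_j(\xi)=\ell_j\ch_{2j}(\xi\otimes\C)$, where
\[
\ell_j=2^{2j}(2^{2j-1}-1)\frac{B_{2j}}{2j},\qquad
\ell_5=\frac{2^{10}\cdot7\cdot73}{132},\qquad
\ell_8=-\frac{2^{12}\cdot7\cdot4681\cdot3617}{510}.
\]
In particular, $\ell_5/7\equiv1$ and $\ell_8/7\equiv4\pmod 7$. Now
\[
\tfrac17\big(L(\xi)-1\big)=a\,\frac{\ell_5}7\,(y+ey')+\Big(ae\,\frac{\ell_8-\ell_5}7+b\,\frac{\ell_8}7\Big)y'.
\]
The coefficient of $y'$ is not in $\Z_{(7)}$, which contradicts~\eqref{eq:sullivan}.
\end{proof}

\section{Shrinkable symplectomorphisms}\label{sec:shrink}

Our singular gluing maps are built from the following objects. Our sign convention is $\iota_{X_H}\omega=dH$.

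\begin{defn}
A \emph{shrinking} of a symplectomorphism $\theta$ of $N$ is a continuous path of homeomorphisms $\{\theta_u\}_{u\in[0,1]}$ from $\id$ to $\theta$ with the following properties. It is supported in a compact set $\K$. For $u>0$, it is a smooth path of symplectomorphisms generated by Hamiltonians $H_u$ supported in $\K$. Finally, $H$ extends continuously to $[0,1]\times N$.
\end{defn}

A shrinking is a trivialization, so it defines $\sigma(\theta)\in\Sm(\Sigma N^+)$.

Let $Q$ be the Kodaira--Thurston manifold obtained as the product of a circle with the $\T^2$-bundle over $S^1$ of monodromy $\left(\begin{smallmatrix}1&7\\0&1\end{smallmatrix}\right)$. It is a parallelizable nilmanifold with an integral symplectic form, and $H_1(Q;\Z)=\Z^3\oplus\Z/7$.

\begin{prop}\label{prop:key}
Let $(k,B)$ be either $(3,Q)$ or $(1,T^*Q)$, and set $m=11+k$. Then $\C^m\times B$ has a symplectomorphism $\theta$ with a shrinking for which $\sigma(\theta)$ is $7$-essential. The support can be taken arbitrarily close to $\{0\}\times B$.
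\end{prop}

We first construct a family of symplectomorphisms of $T^*S^{11}$ (Section~\ref{sec:comm}). After three preparatory lemmas (Section~\ref{sec:prep}), we transplant it into $\C^m$ and rescale it (Section~\ref{sec:keyproof}).

\subsection{A family of commutators}\label{sec:comm}

\begin{lem}\label{lem:f}
There is a based map $f:P^8\to\Diff_\partial(D^{11})$ whose derivative $df:P^8\wedge S^{11}\to GL_{11}(\R)$ is stably essential, but null-homotopic in $\Homeo(\R^{11})$.
\end{lem}

\begin{proof}
By Milnor~\cite[Lemma 9.1]{Mi}, some class in $\Sm(P^8)$ has nonzero image in $\widetilde{KO}(P^8)=\Z/7$. It lifts to $\Top(11)/O(11)$, because the map from this space to $\Top/O$ is $13$-connected~\cite[Essay V, \S5]{KS}. Precompose with the Adams map $P^{20}\to P^8$, which is an isomorphism in $K$-theory~\cite{Ad,CN}. We obtain a map $P^{20}\to\Top(11)/O(11)$ whose composite to $BO$ is essential.

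Morlet's theorem gives $\Diff_\partial(D^{11})\simeq\Omega^{12}(\Top(11)/O(11))$, and identifies the derivative with the map induced by $\Omega(\Top(11)/O(11))\to O(11)$; see~\cite[Essay V, \S3]{KS} and~\cite{BL,CSS2}. The adjoint of our map is the required $f$. The last claim holds because two consecutive maps in a fibre sequence have null-homotopic composite.
\end{proof}

Let $W=T^*S^{11}$. Identify $D^{11}$ with a disc $D\subset S^{11}$, and let $\Lambda$ be a cotangent fibre over a point outside $D$. We regard $\Lambda^+=S^{11}$ as a subspace of $W^+$.

\begin{lem}\label{lem:comm}
There is a trivialized family $G$ of compactly supported symplectomorphisms of $W$, indexed by $P^8$, such that the restriction
\[
x=\sigma(G)|_\Lambda\in\Sm(\Sigma P^8\wedge\Lambda^+)=\Sm(P^{20})
\]
satisfies $\vb(x)\neq0$.
\end{lem}

\begin{proof}
We may assume that every $f_a$ is the identity near $\partial D$. Its cotangent lift $F_a$ is supported in $U=W|_D=D\times\R^{11}$, where
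\[
F_a(q,p)=\big(f_a(q),(df_a)_q^{-T}p\big).
\]
This is the composite of $f_a\times\id$ with $(q,p)\mapsto(q,(df_a)_q^{-T}p)$. The first factor is trivialized by the Alexander trick. By polar decomposition, $df^{-T}$ is homotopic to $df$, so Lemma~\ref{lem:f} trivializes the second. We obtain a trivialization $F^v$ supported in $U$, and a class
\[
\sigma(F)\in\Sm(\Sigma P^8\wedge D/\partial D)=\Sm(P^{20}).
\]
Along the zero-section, the derivative of $F$ is $df\oplus df^{-T}$. Hence $\vb(\sigma(F))=\pm2[df]$, which is nonzero in $\widetilde{KO}(P^{20})=\Z/7$.

Let $\tau$ be the model Dehn twist along the zero-section, and set
\[
G^v_a=\tau\,F^v_a\,\tau^{-1}(F_a^v)^{-1}.
\]
The map $F^v_a\tau^{-1}(F^v_a)^{-1}$ is supported in $F^v_a(\operatorname{supp}\tau)$. So all the $G^v_a$ are supported in one compact set, and $G=G^1$ is a trivialized family of symplectomorphisms.

Near $\Lambda$ we have $G^v_a=\tau F^v_a\tau^{-1}$. By (S1) and (S2), $x$ is therefore the pullback of $\sigma(F)$ by
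\[
\Lambda^+\overset{\tau^{-1}}{\longrightarrow}W/(W\setminus U)\simeq D/\partial D.
\]
The disc $\tau^{-1}(\Lambda)$ projects with degree $\pm1$ onto $S^{11}$. Hence this map has degree $\pm1$, and $\vb(x)\neq0$.
\end{proof}

\subsection{Three lemmas}\label{sec:prep}

The first lemma turns a family of symplectomorphisms into a single one.

\begin{lem}\label{lem:moser}
Let $V$ and $Z$ be symplectic manifolds, with $V$ connected, non-compact, and $H^1_c(V;\R)=0$. Let $\{g_z\}_{z\in Z}$ be a smooth family of symplectomorphisms of $V$ such that $\tilde g(x,z)=(g_z(x),z)$ has compact support. Then there are diffeomorphisms $g^\eps$ of $V\times Z$, smooth in $\eps\in[0,\eps_0]$ and supported in a fixed compact set, such that $g^0=\tilde g$ and $g^\eps$ preserves $\eps\omega_V+\omega_Z$ for $\eps>0$.

The construction depends smoothly on auxiliary parameters in a compact set, and gives $g^\eps=\id$ if $\tilde g=\id$.
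\end{lem}

\begin{proof}
The form $\eta=\tilde g^*\omega_V-\omega_V$ is closed, compactly supported, and zero on the fibres $V\times\{z\}$. In local coordinates on $Z$, write its mixed part as $\sum dz^i\wedge\eta_i$. On each fibre, $\eta_i$ is closed, so it is the differential of a unique compactly supported function $k_i$. Then $\beta=-\sum k_i\,dz^i$ is globally defined. The closed form $\eta-d\beta$ only has terms $dz^i\wedge dz^j$. Its coefficients are thus constant along the fibres, and so vanish.

Set $\Omega_t=\eps\omega_V+\omega_Z+t\eps\,d\beta$, so that $\tilde g^*\Omega_0=\Omega_1$. Write $X=(X^V,X^Z)$. Moser's equation $\iota_X\Omega_t=-\eps\beta$ reads
\[
\omega_V(X^V,\nu)+t\,d\beta(X^Z,\nu)=0,\qquad
\omega_Z(X^Z,\zeta)+t\eps\,d\beta(X,\zeta)=-\eps\beta(\zeta),
\]
for $\nu\in TV$ and $\zeta\in TZ$. At $\eps=0$ this linear system is invertible, with solution $0$. For small $\eps$, it thus has a unique solution, which is compactly supported and smooth in $(\eps,t)$. If $\phi^\eps$ is its time-one flow, then $g^\eps=\tilde g\circ\phi^\eps$ has the required properties.
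\end{proof}

The second lemma provides two ways of placing $W\times\C^k$ in $\C^m$. Let $\mathcal N$ be a small tubular neighbourhood of $S^{11}\times\{0\}$ in $W\times\C^k$, so that $\mathcal N^+\simeq W^+\wedge S^{2k}$. Let $i:\Lambda^+\wedge S^{2k}\to W^+\wedge S^{2k}$ be the inclusion.

\begin{lem}\label{lem:emb}
There are symplectic embeddings $\iota_0,\iota_1:\mathcal N\to\C^m$ whose collapse maps $c_j:S^{2m}\to\mathcal N^+$ satisfy $c_1-c_0=i\circ\gamma$ in $\pi_{2m}(\mathcal N^+)$, with $\gamma$ a generator of $\pi_{11}^s$.
\end{lem}

\begin{proof}
By the Gromov--Lees $h$-principle~\cite{EM}, there are two Lagrangian immersions $S^{11}\to\C^{11}$ whose derivatives differ by a generator of $\pi_{11}(U(11))=\Z$. We take them with transverse double points, and extend them to symplectic immersions $e_j$ of a neighbourhood of the zero-section of $W$.

Choose $\phi:S^{11}\to\R$ taking different values at the two preimages of each double point. Let $\psi$ be the time-one flow of $\phi(q)\operatorname{Im}z_1$ on $W\times\C^k$. On $S^{11}\times\{0\}$, it only shifts $\operatorname{Re}z_1$ by $\pm\phi(q)$. So $\iota_j=(e_j\times\id)\circ\psi$ is injective there, and it embeds $\mathcal N$ if $\mathcal N$ is small enough. The derivatives of $\iota_0$ and $\iota_1$ along $S^{11}$ still differ by a generator of $\pi_{11}(U)$. Note that $\pi_{11}(U)\to\pi_{11}(O)$ is an isomorphism.

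Since $k\geq1$, we have $\mathcal N\cong S^{11}\times\R^{l}$ with $l=11+2k\geq13$. Thus $\mathcal N^+\simeq S^l\vee S^{l+11}$, where $i$ is the inclusion of the first summand, and $\pi_{2m}(\mathcal N^+)=\pi_{11}^s\oplus\Z$. The second component of $c_j$ is its degree, which is $1$. The first is the framed bordism class of the sphere $\iota_j(S^{11})$. The two stable framings differ by a generator of $\pi_{11}(O)$, so these classes differ by a generator of $\operatorname{im}J=\pi_{11}^s$.
\end{proof}

The third lemma is where the torsion in $H_1(Q)$ is used.

\begin{lem}\label{lem:retract}
There is a map $\kappa:B^+\wedge S^{2k}\to P^8$ with a homotopy section.
\end{lem}

\begin{proof}
In both cases $B^+\wedge S^{2k}$ is $A=Q_+\wedge S^6$. This is a $5$-connected complex of dimension $10$, and $H_7(A)$ has a summand $\Z/7$. Since $\pi_i(P^8)=0$ for $8\leq i\leq12$, the projection onto this summand is induced by a map $\kappa:A\to P^8$. The Hurewicz map $\pi_7(A)\to H_7(A)$ is onto, and its kernel is $2$-torsion. So a generator of the summand comes from an element of order $7$, which extends to a map $P^8\to A$. Its composite with $\kappa$ is a homology isomorphism, hence a homotopy equivalence.
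\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}\label{sec:keyproof}

After a homotopy of $f\circ\kappa$, the family $G\circ\kappa$ is smooth in $(b,z)\in B\times\C^k$ and equal to the identity outside a compact set. Apply Lemma~\ref{lem:moser} with $V=W$, $Z=\C^k$, and $b$ as a parameter, and fix a small $\eps>0$. Conjugate the result by $(q,p,z)\mapsto(q,\eps t^2p,tz)$ with $t$ small. This gives symplectomorphisms of the standard $W\times\C^k$ supported in $\mathcal N$. Transplanting them by $\iota_j$, we get two families $g_0,g_1$ of compactly supported symplectomorphisms of $\C^m$, indexed by $B^+$.

The Moser correction and the conjugation are isotopies. By (S1) and (S3),
\[
\sigma(g_j)=c_j^*\kappa^*\sigma(G)\in\Sm(\Sigma B^+\wedge S^{2m}).
\]
Lemma~\ref{lem:emb} then gives $\sigma(g_1)-\sigma(g_0)=\pm\kappa^*(\gamma\cdot x)$. This is $7$-essential by Lemmas~\ref{lem:product}, \ref{lem:comm} and~\ref{lem:retract}. Hence one of the two families, which we call $g$, has a $7$-essential class. By (S4), we may compute it with the Alexander trivialization.

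Apply Lemma~\ref{lem:moser} again, now to $g$, with $V=\C^m$ and $Z=B$. Let $\delta_u(z,b)=(uz,b)$, so that $\delta_u^*(\omega_0+\omega_B)=u^2\omega_0+\omega_B$. For small $u_0>0$ and $0<u\leq u_0$, the map
\[
\theta_u=\delta_u\circ g^{u^2}\circ\delta_u^{-1}
\]
is a symplectomorphism of $\C^m\times B$. It is supported within distance $O(u)$ of $\{0\}\times B$, and it moves the $B$-coordinate by $O(u^2)$. So $\theta_u\to\id$ uniformly as $u\to0$.

As $H^1_c(\C^m\times B;\R)=0$, this path is generated by compactly supported Hamiltonians $H_u$. Let $E$ be the Euler vector field of $\C^m$. The pullback by $\delta_u$ of the generating vector field is
\[
u^{-1}\big(E-(g^{u^2})_*E\big)+(\partial_ug^{u^2})\circ(g^{u^2})^{-1}.
\]
It has size $O(u^{-1})$ and is supported in a fixed compact set. The derivative of $H_u\circ\delta_u$ along $\C^m$ is therefore $O(u)$. Integrating from infinity gives $H_u=O(u)$. After rescaling the parameter, we have a shrinking of $\theta=\theta_{u_0}$.

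Finally, the paths $u\mapsto\delta_u\circ g^{tu^2}\circ\delta_u^{-1}$, for $t\in[0,1]$, deform this shrinking to the fibrewise Alexander trivialization of a rescaling of $\tilde g$. By (S1) and (S3), $\sigma(\theta)=\sigma(g)$. \qed

\section{Proof of Theorem~\ref{thm:unique}}\label{sec:unique}

We convert a shrinking into a symplectic homeomorphism (Section~\ref{sec:tori}), and then deduce Theorem~\ref{thm:unique} and its corollaries (Section~\ref{sec:cors}).

\subsection{Mapping tori}\label{sec:tori}

Let $R$ be a connected symplectic manifold, and let $s:R\to\R/\Z$ be a smooth map which is onto on $\pi_1$. Assume that the vector field $X_s$ dual to $ds$ has a complete flow $\chi^t$. This flow preserves $s$. Let $\tilde R$ be the cyclic cover on which $s$ is real-valued, and let $\delta$ be the deck transformation with $s\circ\delta=s+1$. A symplectomorphism $\theta$ of $N$ defines a symplectic manifold
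\[
E_\theta=(N\times\tilde R)\big/(x,y)\sim(\theta(x),\delta(y)).
\]
If $\theta$ is supported in $\K$, then $E_\theta$ contains $(N\setminus\K)\times R$.

\begin{prop}\label{prop:Phi}
A shrinking of $\theta$ supported in $\K$ determines a symplectic homeomorphism $\Phi:N\times R\to E_\theta$. It is the identity on $(N\setminus\K)\times R$, and it moves the $R$-coordinate along $\chi$. Relative to $(N\setminus\K)\times R$, the class $\varsigma(\Phi)$ is, up to sign, the pullback of $\sigma(\theta)$ by
\[
\id\times s:N\times R\longrightarrow N^+\wedge S^1.
\]
\end{prop}

\begin{proof}
For a smooth function $\mu:\R\to[0,1]$, define a homeomorphism of $N\times\tilde R$ by
\[
\Phi_\mu(x,y)=\big(\theta_{\mu(s)}(x),\,\chi^{t}(y)\big),\qquad
t=\mu'(s)\,H_{\mu(s)}\big(\theta_{\mu(s)}(x)\big),\quad s=s(y).
\]
If $\mu>0$, this map is smooth. Its first component pulls $\omega_N$ back to $\omega_N+ds\wedge dt$. Its second pulls $\omega_R$ back to $\omega_R+dt\wedge ds$. So $\Phi_\mu$ is then a symplectomorphism.

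Now fix $\mu$ with $\mu=0$ on $(-\infty,\frac13]$ and $\mu=1$ on $[\frac23,\infty)$, and set $\mu_\eps=\eps+(1-\eps)\mu$. Both $\theta_u$ and $H_u$ are continuous up to $u=0$. Hence $\Phi_{\mu_\eps}\to\Phi_\mu$ locally uniformly, and likewise for the inverses. Near $s=0$ the map $\Phi_\mu$ is the identity, and near $s=1$ it is $\theta\times\id$. Its restriction to $\{0\leq s\leq1\}$ therefore descends to a symplectic homeomorphism $\Phi:N\times R\to E_\theta$.

Scaling $t$ to zero is an isotopy from $\Phi$ to $(x,y)\mapsto[\theta_{\mu(s)}(x),y]$. The deformation~\eqref{eq:germ} reduces the germs of this map to their vertical parts, and these are the germs which define $\sigma(\theta)$.
\end{proof}

\subsection{Closed examples}\label{sec:cors}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Take $\theta$ from Proposition~\ref{prop:key} with $B=Q$, and implant it in $N=\T^{28}\times Q$ using a Darboux ball of $\T^{28}$. Let $R=\T^{2j}$ with $j\geq1$, and let $s$ be a coordinate. All tori have the standard form. Set $M_0=N\times R$ and $M_1=E_\theta$, both of dimension $32+2j$.

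Proposition~\ref{prop:Phi} gives a symplectic homeomorphism $\Phi:M_0\to M_1$. The collapse $\T^{28}\to S^{28}$ and the map $s:R_+\to S^1$ have stable sections. Hence $\varsigma(\Phi)\neq0$.

Suppose that $h:M_1\to M_0$ is a diffeomorphism. By Malcev's theorem, the homeomorphism $h\circ\Phi$ of the nilmanifold $M_0$ is homotopic to an affine diffeomorphism. Nilmanifolds are topologically rigid: a self-homotopy equivalence of $M_0\times[0,1]$ which is a homeomorphism on the boundary is homotopic, relative to the boundary, to a homeomorphism~\cite{FH}. So $h\circ\Phi$ is concordant to a diffeomorphism. By~\eqref{eq:chain}, $\varsigma(\Phi)=\varsigma(h\circ\Phi)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lag}]
Let $\overline M_j$ be $M_j$ with the opposite form. The symplectic homeomorphism $\Phi\times\Phi:M_0\times\overline M_0\to M_1\times\overline M_1$ maps the diagonal onto the diagonal. The periods of a diagonal are those of the form on $M_j$. They are integers for $M_0$. They are the same for $M_1$, because $\Phi$ is the identity outside a compact subset of $B^{28}\times Q\times R$, and this set has $H^2_c=0$.
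\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:global}]
On $M_0\times M_1$, consider $\Psi(x,y)=(\Phi^{-1}(y),\Phi(x))$. By~\eqref{eq:chain}, $\varsigma(\Psi)$ restricts to $\varsigma(\Phi)\neq0$ on $M_0\times\{y\}$. Sufficiently close homeomorphisms of a closed manifold are isotopic~\cite{EK}. So every uniform limit of diffeomorphisms has $\varsigma=0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We describe a Liouville manifold with two ends (Section~\ref{sec:R}), and use it to build a compact $C^0$ symplectic manifold with smooth convex boundary (Section~\ref{sec:X0}). We then close it up (Section~\ref{sec:cap}) and show that the result cannot be smoothed (Section~\ref{sec:nonsmooth}). Throughout, $n\geq35$ and $d=n-16$.

\subsection{A Liouville manifold with two ends}\label{sec:R}

The following is one of the constructions of~\cite{MNW}. Choose a totally real number field of degree $d$. Its real embeddings make its ring of integers a lattice $\mathcal O\subset\R^d$; set $\T^d=\R^d/\mathcal O$. The group $\mathcal U$ of totally positive units acts on $T^*\T^d$ by
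\[
u\cdot(q_i,p_i)_i=(u_iq_i,\,u_i^{-1}p_i)_i .
\]
This action preserves $\lambda_R=\sum p_i\,dq_i$ and $r=p_1\cdots p_d$. By Dirichlet's unit theorem, the vectors $(\log u_1,\dots,\log u_{d-1})$ form a lattice in $\R^{d-1}$. Therefore
\[
R=\{p_1,\dots,p_{d-1}>0\}/\mathcal U
\]
is an exact symplectic manifold of dimension $2d$. The function $r$ identifies it with $Y\times\R$, where $Y=(\T^d\times\R_{>0}^{d-1})/\mathcal U$ is closed and connected. The Liouville field $Z_R=\sum p_i\partial_{p_i}$ satisfies
\begin{equation}\label{eq:ends}
Z_R(r)=d\cdot r,
\end{equation}
so it points outwards at both ends.

Choose a linear function of $\log p_1,\dots,\log p_{d-1}$ which maps this lattice onto $\Z$. It defines $s:R\to\R/\Z$, which factors through $Y$ and is onto on $\pi_1$. The field $X_s$ is tangent to the tori $\{p=\text{const}\}$. Its flow is thus complete and preserves $r$.

\subsection{A singular domain with smooth convex boundary}\label{sec:X0}

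Let $N=\C^{12}\times T^*Q$, with its standard Liouville form $\lambda_N$ and Liouville field $Z_N$. Take $\theta$ and $\K$ from Proposition~\ref{prop:key}, and $\Phi:N\times R\to E_\theta$ from Proposition~\ref{prop:Phi}. Since $\Phi$ preserves $r$, we can define
\[
\widehat X=\big(N\times R\big)\big|_{r<1/2}\ \cup_\Phi\ E_\theta\big|_{r>-1/2},
\]
gluing over $|r|<\frac12$. This is a $C^0$ symplectic manifold of dimension $32+2d=2n$. It is smooth and symplectic outside the compact set $\K\times\{|r|\leq\frac12\}$. The maps $\id$ and $\Phi$ together give a homeomorphism
\[
h:N\times R\longrightarrow\widehat X .
\]

Write $N=\R^{28}\times Q$. Choose a proper function $\varrho:N\to[0,\infty)$ which depends only on the norm in $\R^{28}$, vanishes near $\K$, and satisfies $Z_N(\varrho)>0$ wherever $\varrho>0$. It descends to $E_\theta$ and is preserved by $\Phi$. Set
\[
X_0=\{\varrho+r^2\leq1\}\subset\widehat X,\qquad\Gamma=\partial X_0 .
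\]
Then $h$ identifies the pair $(X_0,\Gamma)$ with $(D^{29},S^{28})\times Q\times Y$. In particular, $\Gamma$ is closed and connected.

\begin{lem}\label{lem:convex}
The hypersurface $\Gamma$ lies in the smooth part of $\widehat X$ and is a convex contact-type boundary of $X_0$.
\end{lem}

\begin{proof}
At a point of $\Gamma$ with $|r|\leq\frac12$ we have $\varrho>0$, so its $N$-coordinate is not in $\K$. This proves the first claim.

Since $H^1_c(N;\R)=0$, we have $\theta^*\lambda_N-\lambda_N=dk$ with $k$ compactly supported. Enlarging $\K$ at the outset, we may assume that it contains the support of $k$. Choose a function $\phi$ on $N\times\R$, supported in $\K\times\R$, with
\[
\phi(\theta(x),s+1)=\phi(x,s)+k(x).
\]
For instance, extend $\mu(s)\,k(\theta^{-1}(x))$ from $0\leq s\leq1$ using this relation. Then $\lambda_N+\lambda_R-d\phi$ descends to $E_\theta$. Near $\Gamma$, it patches with $\lambda_N+\lambda_R$ on the other piece to a primitive of the symplectic form.

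The corresponding Liouville field is $Z=Z_N+Z_R-X_\phi$, with $\phi=0$ on the other piece. The field $X_\phi$ annihilates $\varrho$, which vanishes near its support. It also annihilates $r$, since its $R$-component is a multiple of $X_s$. By~\eqref{eq:ends}, along $\Gamma$ we get
\[
Z(\varrho+r^2)=Z_N(\varrho)+2d\cdot r^2>0.\qedhere
\]
\end{proof}

\subsection{Closing up}\label{sec:cap}

\begin{lem}\label{lem:handles}
There is a Weinstein cobordism $C$ with negative boundary $\Gamma$ such that the classifying map $C\to BU$ of its tangent bundle is $34$-connected.
\end{lem}

\begin{proof}
The contact structure gives $\Gamma$ a stable complex structure. We do surgery below the middle dimension~\cite[Lemma 3]{Kr}. This attaches finitely many handles of index at most $34<n$ to $\Gamma\times[0,1]$, so that the stable complex structure extends over the trace $C$ and $C\to BU$ is $34$-connected.

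The map $BU(n)\to BU$ is $(2n+1)$-connected. So the extension comes from a nondegenerate $2$-form which agrees with the symplectization near $\Gamma$. By Eliashberg's existence theorem~\cite[Theorem 13.1]{CE}, when $n>2$ and all handles have index at most $n$, such a form is homotopic relative to the negative boundary to a Weinstein structure.
\end{proof}

Every closed cooriented contact manifold is the concave boundary of a compact symplectic manifold~\cite{CoE,La}. Choose such a cap $C'$ for the positive boundary of $C$. After the usual rescaling and insertion of collars, we obtain a closed connected $C^0$ symplectic manifold
\[
X=X_0\cup_\Gamma C\cup C'.
\]

\subsection{There is no smooth structure}\label{sec:nonsmooth}

Suppose that the topological manifold $X$ has a smooth structure. We compare it with two others.

A neighbourhood of $X_0$ is identified by $h$ with an open subset of the smooth manifold $N\times R$. Its inclusion in $X$ has a class $a\in\Sm((X_0)_+)$. A neighbourhood of $C$ has the smooth structure coming from its construction, and its inclusion in $X$ has a class $b\in\Sm(C_+)$. Near $\Gamma$, the transition from the first structure to the second is $h$. So~\eqref{eq:chain} gives
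\begin{equation}\label{eq:MV}
a|_\Gamma=\varsigma(h)|_\Gamma+b|_\Gamma .
\end{equation}

Choose a loop $S^1\to Y$ on which $s$ has degree one, and pull~\eqref{eq:MV} back to
\[
A=S^{28}\times Q\times S^1\longrightarrow\Gamma .
\]
Let $A_-\subset A$ be the part where $r\leq0$; it corresponds to the lower hemisphere of $S^{28}$. We examine the three terms in turn.

\emph{The class $\varsigma(h)|_A$ is $7$-essential and vanishes on $A_-$.} Near $\Gamma$, the map $h$ is the identity where $r<\frac12$, and equals $\Phi$ where $r>-\frac12$. By Proposition~\ref{prop:Phi}, $\varsigma(h)|_A$ is the pullback of $\pm\sigma(\theta)$ by the collapse
\[
A_+\longrightarrow A/A_-\longrightarrow S^{28}\wedge Q_+\wedge S^1=N^+\wedge S^1 .
\]
The composite has a stable section, since a product of spaces splits stably. The claim follows from Proposition~\ref{prop:key}.

\emph{The class $b|_A$ has order prime to $7$.} The $34$-skeleton of $BU$ is a finite complex with only even cells. By Lemma~\ref{lem:handles}, its inclusion in $BU$ lifts to $C$. As $\dim A=33$, the map $A\to C$ factors through this lift up to homotopy. The claim follows from~\eqref{eq:even}.

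\emph{The class $a|_A$ is determined by $a|_{A_-}$.} Indeed, it extends over $D^{29}\times Q\times S^1$, and the inclusion of $A_-$ in this space is a homotopy equivalence.

Let $e$ be the order of $b|_A$. Multiplying~\eqref{eq:MV} by $e$ gives $e\,a|_A=e\,\varsigma(h)|_A$. The right-hand side vanishes on $A_-$, so $e\,a|_A=0$ by the third claim. Hence $e\,\varsigma(h)|_A=0$ with $7\nmid e$. This contradicts the first claim, and Theorem~\ref{thm:main} is proved. \qed

\section{Further discussion}

\begin{rem}[The definition]
One may require each transition map to be a uniform limit of symplectic embeddings on its whole domain, rather than near each point. Theorem~\ref{thm:main} still holds. If the Darboux charts are small enough, every non-smooth transition map is a restriction of $\Phi_\mu^{\pm1}$, which is the limit of the symplectomorphisms $\Phi_{\mu_\eps}^{\pm1}$.
\end{rem}

\begin{rem}[The role of the two ends]
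The function $r$ separates the two ends of $R$ by a compact hypersurface. This is what keeps the singular set away from $\Gamma$. At the same time, $d$ can be arbitrarily large, while the obstruction stays in a fixed degree, low enough for subcritical handles to reach it. A connected Weinstein manifold of dimension at least four has only one end, so it could not replace $R$.
\end{rem}

\begin{rem}[What remains open]
Our examples are high-dimensional, and we do not expect $34$ and $70$ to be optimal. They do not decide Hofer's question on spheres, nor whether every closed $C^0$ symplectic manifold has the homotopy type of a symplectic one. The homeomorphism of Corollary~\ref{cor:lag} is only locally a limit of symplectic maps. It therefore does not decide whether a limit of Hamiltonian diffeomorphisms, as considered in~\cite{ACLS}, can change the diffeomorphism type of a Lagrangian.
\end{rem}

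\end{document}
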